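\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Th}{\widehat{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ig}{\operatorname{Ig}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\vol}{\operatorname{vol}}

\title{Global Jacquet--Langlands transfer for regular parameters over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

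\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a global function field. Let $G^*$ be a split adjoint group over $F$, and let $G$ be an inner form of $G^*$. Let $\pi$ be a cuspidal automorphic representation of $G(\A)$ whose Lafforgue parameter is regular and stable, for instance one with Zariski dense image. We prove that $\pi$ agrees at almost all places with a cuspidal representation of $G^*(\A)$, and that the characters of the two near equivalence classes are stable and are transfers of each other. Nothing is assumed about the characteristic or about the local components of $\pi$. For regular elliptic parameters which are not stable, we prove the same character identity for global packets built from the cohomology of shtukas.
\end{abstract}

\tableofcontents

\section{Introduction}

Langlands functoriality predicts that the automorphic representations of a reductive group can be transferred to its quasi-split inner form. The usual approach is to stabilize the trace formula. Fu \cite{Fu} found a way to prove local stability without endoscopy. He observed that a packet is an eigenvector for the geometric Hecke operators, that these operators translate Kottwitz invariants by the weights of a representation of the dual group, and that the weights equi-distribute. In this paper we carry that argument over to global function fields and use it to compare the cuspidal spectra of inner forms.

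Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over a finite field $k$, with adeles $\A$ and absolute Galois group $\Gamma$. Let $G^*$ be a split adjoint semisimple group over $F$. Let $\Gh$ be its dual group over $\Ql$, with center $Z$. Let $G$ be an inner form of $G^*$.

A \emph{parameter} is a continuous, semisimple, almost everywhere unramified homomorphism $\sigma:\Gamma\to\Gh(\Ql)$, up to conjugacy. We write $S_\sigma$ for its centralizer. Two parameters are \emph{nearly equivalent} if $V\circ\sigma\cong V\circ\sigma'$ for every representation $V$ of $\Gh$. For a near equivalence class $c$, let $\cA_c(G)$ be the sum of the irreducible subspaces of cusp forms on $G(F)\backslash G(\A)$ whose Satake parameters are almost everywhere the Frobenius classes of $c$. By V.~Lafforgue \cite{Laf}, the space of cusp forms is the direct sum of the $\cA_c(G)$.

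\begin{definition}
Let $c$ be a near equivalence class and $\sigma\in c$.
\begin{enumerate}
\item $c$ is \textbf{elliptic} if $S_\sigma$ is finite.
\item $c$ is \textbf{stable} if $S_{\sigma'}=Z$ for all $\sigma'\in c$.
\item $c$ is \textbf{regular} if the identity component of the Zariski closure of $\sigma(\Gamma)$ contains a regular semisimple element of $\Gh$.
\end{enumerate}
\end{definition}

Conditions 1 and 3 can be read off from the adjoint representation, so they do not depend on $\sigma$. All three conditions hold if $\sigma(\Gamma)$ is Zariski dense, or if it contains a regular unipotent element.

Two test functions on inner forms \emph{match} if they have the same stable orbital integrals (Subsection \ref{ss:stable}). The following is the non-endoscopic case of the conjectures of Langlands, Kottwitz and Arthur on the discrete spectrum (\cite{Kot84}, \cite{Art}).

\begin{conjecture}[Global Jacquet--Langlands correspondence]\label{conj}
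Let $c$ be stable. Then the character of $\cA_c(G)$ is stable, and it is the transfer of the character of $\cA_c(G^*)$. If $\cA_c(G)\neq0$, then $\cA_c(G^*)\neq0$.
\end{conjecture}

Over function fields, the correspondence is known for quaternion algebras \cite{JL}. For central division algebras it was proved under local hypotheses in \cite{LRS}, and in general by Badulescu--Roche \cite{BR}. These groups have no endoscopy. For general $G$ we know of no earlier result that is free of local hypotheses.

Our main result is Conjecture \ref{conj} for regular parameters.

\begin{theorem}[Subsections \ref{ss:equi} and \ref{ss:transfer}]\label{thm:main}
Let $c$ be regular and stable.
\begin{enumerate}
\item If $f$ on $G(\A)$ matches $f^*$ on $G^*(\A)$, then
$$\tr(f\mid\cA_c(G))=\tr(f^*\mid\cA_c(G^*)).$$
In particular, the character of $\cA_c(G)$ is stable.
\item $\cA_c(G)\neq0$ if and only if $\tr(f^*\mid\cA_c(G^*))\ne0$ for some $f^*$ that matches a test function on $G(\A)$. In particular, $\cA_c(G)\neq 0$ implies $\cA_c(G^*)\neq0$.
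\end{enumerate}
\end{theorem}

If $c$ is not stable, the character of $\cA_c(G)$ should not be stable either, and one has to enlarge the space. For an elliptic $\sigma$ and a representation $\psi$ of $S_\sigma$, the cohomology of shtukas provides a graded representation $H_\psi[\sigma]$ of $G(\A)$ (Subsection \ref{ss:packet}). For trivial $\psi$ it is the space of cusp forms with parameter $\sigma$. Following \cite{Fu}, we take for $\psi$ the regular representation of $S_\sigma/Z$ and put
\begin{equation}\label{eq:theta}
\Pi_\sigma:=H_{\mathcal O(S_\sigma/Z)}[\sigma],\qquad
\Theta_c^G(f):=\sum_{\sigma\in c}\frac{\tr(f\mid\Pi_\sigma)}{|S_\sigma/Z|}.
\end{equation}
Throughout, traces on graded spaces are alternating sums.

\begin{theorem}[Subsection \ref{ss:equi}]\label{thm:packet}
Let $c$ be regular and elliptic. Then $\bigoplus_{\sigma\in c}\Pi_\sigma$ is admissible. If $G,G'$ are inner forms of $G^*$ and $f,f'$ match, then $\Theta_c^G(f)=\Theta_c^{G'}(f')$.
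\end{theorem}

\subsection{Sketch of the proof}

We choose an auxiliary place $v$ at which the Frobenius class $\chi\in\Th$ of $c$ is in general position. For a generic dominant cocharacter $\nu$, the shtukas with Iwahori level at $v$ and one leg at $v$ of relative position $\nu$ form a smooth stack $\Ig^\nu$ of finite type, an Igusa variety. We compute the trace of a Hecke operator on its cohomology in two ways.

On the spectral side, $\Ig^\nu$ accounts for one graded piece of the Wakimoto filtration on the nearby cycles of a stack of shtukas. Since $\chi$ is in general position, Frobenius separates this piece from the others. So the $(\chi,c)$-part of the cohomology of $\Ig^\nu$ is
$$\bigoplus_{\sigma\in c}H_{\nu|S_\sigma}[\sigma]$$
(Proposition \ref{prop:weight}). For stable $c$ this is $\cA_c(G)$, for every $\nu$ in the coroot lattice.

On the geometric side, the trace is a sum of adelic orbital integrals. A conjugacy class $\delta$ with centralizer $T_a$ occurs exactly when
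$$\inv(\delta)+\overline\nu=0\quad\text{in the finite group } X_*(T_a)_\Gamma$$
(Proposition \ref{prop:sum}).

Now we average over $\nu$. The classes $\overline\nu$ are equi-distributed, so the geometric side becomes a sum of stable orbital integrals whose coefficients do not depend on $G$. The spectral side becomes a fixed multiple of $\Theta^G_c$.

One difficulty is that the Lefschetz formula for $\Ig^\nu$ holds only for operators close to a power of its own Frobenius, and this Frobenius depends on $\nu$. We show that the formula holds on an open cone of operators (Proposition \ref{prop:cone}), and we choose the $\nu$'s so that their cones overlap.

\subsection{Comments on Theorem \ref{thm:main}}

The proof uses neither the Arthur--Selberg trace formula, nor the fundamental lemma, nor endoscopic transfer. For this reason it works in every characteristic.

We do not prove Conjecture \ref{conj} in full. Parameters that are not regular, such as those with finite image, are not treated. For $c$ elliptic but not stable, we do not show that $\Pi_\sigma$ is concentrated in degree zero, and we do not deduce a transfer of cusp forms from Theorem \ref{thm:packet}.

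The averaging argument is Fu's. It has other local applications in \cite{KV} and \cite{Han}. The spaces $H_\psi[\sigma]$ are a variant of those of Lafforgue--Zhu \cite{LZ}, which rest on an idea of Drinfeld. Our count of fixed points follows the pattern of \cite{NN}, \cite{Shin} and \cite{HK2}. Removing non-elliptic terms with a very regular Hecke operator at one place goes back to Flicker--Kazhdan \cite{FK}. The relation between Wakimoto sheaves, Igusa varieties and generic Satake parameters is familiar from Shimura varieties, see \cite{YZ}. Li-Huerta \cite{LH} relates global shtukas to the local Hecke operators used by Fu. This explains the analogy, but we do not use it.

\section{Basic notions}

Fix a prime $\ell$ invertible in $k$, a square root of $|k|$ in $\Ql$, and an isomorphism $\Ql\cong\mathbb C$. Let $T\subseteq B\subseteq G^*$ be a split maximal torus and a Borel subgroup, and let $W$ be the Weyl group. Put $X_*:=X_*(T)=X^*(\Th)$, and let $2\rho$ be the sum of the positive roots. For dominant $\nu$, let $V_\nu$ be the irreducible representation of $\Gh$ with highest weight $\nu$. We write $V[\lambda]$ for weight spaces, and view elements of $\Th$ as characters of $X_*$.

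Let $\breve F:=F\otimes_k\overline k$, with adeles $\breve\A$ and Frobenius automorphism $\varphi$. For a place $x$, let $\Fr_x$ be a geometric Frobenius element in the Weil group $\mathcal W_F$. Test functions are regarded as measures.

\subsection{Stable conjugacy and the Kottwitz set}\label{ss:stable}

A strongly regular point $a$ of $T/W$ over a field determines a torus $T_a$ over that field. It is canonically isomorphic to the centralizer of any element above $a$ in any inner form, and Galois acts on its cocharacters through $W$. We define orbital integrals $O_\delta$ using the same Haar measure on $T_a$ for all $\delta$ above $a$. The stable orbital integral $SO_a$ is the sum of the $O_\delta$ over the conjugacy classes above $a$.

For a large finite set of places $S$, we identify $G(\A^S)$ and $G'(\A^S)$ with $G^*(\A^S)$. Let $e^S$ be the unit of the spherical Hecke algebra of this group. We say that $f=f_S\otimes e^S$ and $f'=f'_S\otimes e^S$ \emph{match} if $SO_a(f_S)=SO_a(f'_S)$ for all strongly regular $a\in(T/W)(F_S)$.

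For an $F$-torus $A$, let $B(F,A)$ and $B(\A,A)$ be the $\varphi$-coinvariants of $A(\breve F)$ and $A(\breve\A)$.

\begin{theorem}[\cite{Kot14}, \cite{HK1}]\label{thm:kot}
We have $B(\A,A)=\bigoplus_xX_*(A)_{\Gamma_x}$, and the sequence
$$0\to\ker^1(F,A)\to B(F,A)\to B(\A,A)\xrightarrow{\ \mathrm{sum}\ }X_*(A)_\Gamma$$
is exact. The group $\ker^1(F,A)$ is finite.
\end{theorem}

Suppose that $A$ splits at $v$, and let $\varpi$ be a uniformizer there. Then $\nu(\varpi)$, placed at one point above $v$, maps to the class of $\nu$ in $X_*(A)_\Gamma$.

\subsection{Recollections on Lafforgue and Xue}

A \emph{level} is the group $K\subseteq G(\A)$ of integral points of a smooth affine model of $G$ over $X$ with connected fibers. Levels are cofinal among compact open subgroups. We write $\breve K\subseteq G(\breve\A)$ for the integral points of the same model.

For a representation $V$ of $\Gh$, consider the geometric generic fiber of the stack of $G$-shtukas with one leg. Let $H_V$ be its compactly supported cohomology with coefficients in the Satake sheaf of $V$, in the colimit over all levels. It is a graded representation of $G(\A)\times\mathcal W_F$. We have $H_{\mathbf 1}=C_c^\infty(G(F)\backslash G(\A))$, in degree zero. If $\nu$ is not in the coroot lattice, the stack is empty and $H_{V_\nu}=0$.

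Let $R$ be the coordinate ring of the affine scheme of homomorphisms from the abstract group $\mathcal W_F$ to $\Gh$. Put $\mathcal B:=R^{\Gh}$. Let $\cV$ be the category whose objects are the representations of $\Gh$, with
$$\Hom_\cV(V,V'):=(R\otimes\Hom(V,V'))^{\Gh}.$$
Each element of $\mathcal W_F$ gives a tautological automorphism of each object.

\begin{theorem}[{\cite[Sections 6, 8, 10--12]{Laf}, \cite{Xue}, \cite{LZ}}]\label{thm:laf}\leavevmode
\begin{enumerate}
\item $V\mapsto H_V$ extends to a functor from $\cV$ to graded representations of $G(\A)$, and $\mathcal W_F$ acts through the tautological automorphisms.
\item Let $K_x$ be hyperspecial. The function $\sigma\mapsto\tr(\sigma(\Fr_x)\mid V')$ in $\mathcal B$ acts on $H_V^{K_x}$ as the spherical Hecke operator attached to $V'$.
\item A character of $\mathcal B$ occurring in a finite-dimensional submodule of $H_V$ is evaluation at a continuous semisimple homomorphism.
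\item An element of $H_{\mathbf 1}^K$ that is finite under the spherical Hecke algebra at each good place is cuspidal.
\end{enumerate}
\end{theorem}

More precisely, \cite{Xue} shows for all reductive groups that the cohomology with $n$ legs is ind-lisse and carries an action of $\mathcal W_F^n$ compatible with fusion. Part 1 is Drinfeld's reformulation of this structure, explained in \cite{LZ}. The continuity in Part 3 comes from the ind-lisse property.

\subsection{Recollections on central sheaves}\label{ss:central}

Let $v$ be a place where $G$ is split, with residue field $k_v$ of order $q_v$, uniformizer $\varpi$, and Iwahori subgroup $I$. Fix a point $\overline v\in X(\overline k)$ above $v$, and let $t^\lambda$ be $\lambda(\varpi)$ placed at $\overline v$. Let $\mathcal P$ be the category of Iwahori-equivariant constructible Weil complexes on the affine flag variety at $v$. It is rigid monoidal under convolution $*$.

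For dominant $\lambda$, put $d=\langle2\rho,\lambda\rangle$, and let $J_\lambda$ be the extension by zero of $\Ql[d](d/2)$ from the Schubert cell of $t^\lambda$. These objects are invertible, and they extend to a family indexed by $X_*$ with $J_\lambda*J_\mu=J_{\lambda+\mu}$. They are the Verdier duals of the Wakimoto sheaves of \cite{AB}. The trace function of $J_\lambda$ is $(-1)^{\langle2\rho,\lambda\rangle}\theta_\lambda$, where $\theta_\lambda$ is Bernstein's element of the Iwahori--Hecke algebra. The central element $\sum_\lambda\dim V[\lambda]\,\theta_\lambda$ acts on spherical vectors as the spherical Hecke operator attached to $V$.

Let $Z_V\in\mathcal P$ be the nearby cycles of the Satake sheaf of $V$, with the Weil structure given by $\Fr_v$.

\begin{theorem}[{\cite{Gai}, \cite[Section 3]{AB}}]\label{thm:ab}
Modifications at distinct points commute. On taking nearby cycles, this gives isomorphisms $J_\epsilon*Z_V\cong Z_V*J_\epsilon$ which are multiplicative in $\epsilon$. The sheaf $Z_V$ has a finite filtration with graded pieces $V[\lambda]\otimes J_\lambda$, where Frobenius acts unipotently on $V[\lambda]$. The isomorphisms respect the filtration and induce the evident isomorphisms on the graded pieces.
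\end{theorem}

Fix a level $K=K^vI$. For $\cS\in\mathcal P$, let $E(\cS)$ be the compactly supported cohomology, over $\overline k$ and with coefficients in $\cS$, of the stack of shtukas of level $K$ with one leg at $\overline v$. It carries commuting actions of the Hecke operators away from $v$ and of the $q_v$-Frobenius $\Fr$.

\begin{theorem}[\cite{Sal}, \cite{EX}]\label{thm:nearby}
The specialization map $E(Z_V)\to H_V^{K}$ is an isomorphism. It commutes with the Hecke operators away from $v$ and carries $\Fr$ to $\Fr_v$.
\end{theorem}

The group $E(\cS*\cS')$ can be computed on the stack of shtukas with two successive modifications at $\overline v$. Moving one of them around by partial Frobenius $\deg v$ times is a universal homeomorphism. Pullback along it gives natural isomorphisms
$$\gamma:E(\cS*\cS')\xrightarrow{\sim}E(\cS'*\cS),$$
which are multiplicative in $\cS'$ and equal to $\Fr$ when $\cS$ is the unit.

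Suppose that $\cS$ is equipped with isomorphisms $J_\epsilon*\cS\cong\cS*J_\epsilon$, multiplicative in $\epsilon$. Let $\vartheta_\epsilon$ be $(-1)^{\langle2\rho,\epsilon\rangle}$ times the composite
$$E(\cS)\cong E(J_{-\epsilon}*\cS*J_\epsilon)\xrightarrow{\gamma}E(J_\epsilon*J_{-\epsilon}*\cS)=E(\cS).$$
This defines an action of $X_*$ commuting with $\Fr$ and with the Hecke operators away from $v$. The construction applies to $Z_V$, to the steps of its filtration, and to each $J_\lambda$. For $\lambda$ in the coroot lattice, it gives
\begin{equation}\label{eq:ES}
\vartheta_\lambda=\Fr\quad\text{on }E(J_\lambda).
\end{equation}

The next lemma is an Iwahori version of \cite[Proposition 6.2]{Laf}. Its proof adapts Lafforgue's argument in the minuscule case.

\begin{lemma}\label{lem:ST}
The isomorphism of Theorem \ref{thm:nearby} carries $\vartheta_\epsilon$ to the Hecke operator $\theta_\epsilon$.
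\end{lemma}

\begin{proof}
Define $E_\eta(\cS)$ like $E(\cS)$, but with an additional generic leg carrying the Satake sheaf of $V$. Thus $E_\eta(\mathbf 1)=H_V^K$. Let $\mathsf S(\cS)$ be the composite
$$E_\eta(\mathbf 1)\to E_\eta(\cS^\vee*\cS)\xrightarrow{\gamma}E_\eta(\cS*\cS^\vee)\to E_\eta(\mathbf 1).$$
Here $\gamma$ also commutes $\cS$ past the generic leg. The nearby cycles of this commutation give the isomorphism of Theorem \ref{thm:ab}. The partial Frobenius moving the fixed leg is defined over the whole trait at $\overline v$, so it commutes with specialization. Hence $\vartheta_\epsilon$ corresponds to $(-1)^{\langle2\rho,\epsilon\rangle}\mathsf S(J_\epsilon)$.

It remains to see that $\mathsf S(J_\epsilon)$ is the Hecke operator given by the trace function of $J_\epsilon$. As $\mathsf S(\cS)$ is a categorical trace, it is multiplicative in $\cS$ and additive in exact triangles \cite{PS}. So it is enough to treat the elements of length zero, for which the claim is clear, and the constant sheaf on a line $P/I\cong\mathbb P^1$, where $P$ is a minimal parahoric.

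In the latter case, all the stacks involved lie over the stack of shtukas of level $K^vP$ with only the generic leg, and the Satake sheaf is pulled back from there. \'Etale locally on that base, the stack with two modifications at $\overline v$ is a product with $\mathbb P^1\times\mathbb P^1$. A point $(y_0,y_1)$ stands for the chain of flags $y_0,y_1,\Fr(y_0)$, and the partial Frobenius is $(y_0,y_1)\mapsto(y_1,\Fr(y_0))$. The first arrow in $\mathsf S(\cS)$ sends a rational point $y$ to the cycle class of $\{y\}\times\mathbb P^1$. The second turns this into the class of $\mathbb P^1\times\{y\}$. The third integrates over the lines $\{y'\}\times\mathbb P^1$ with $y'$ rational. So $y$ is sent to the sum of all rational points. This is the Hecke operator of the characteristic function of $P$, as required.
\end{proof}

\section{A Lefschetz formula for $\Ig^\nu$}

We keep the notation of Subsection \ref{ss:central}. A cocharacter $\nu\in X_*$ is \emph{generic} if it is strictly dominant and $\langle w\omega,\nu\rangle\neq0$ for all $w\in W$ and all fundamental weights $\omega$. In this section we attach a stack of finite type to a generic $\nu$, and we find an open cone of operators whose traces on its cohomology are numbers of fixed points.

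\subsection{Lemmas about $\Ig^\nu$}

Let $\Ig^\nu$ be the stack over $k_v$ of shtukas of level $K=K^vI$ with one leg at $\overline v$, of relative position exactly $t^\nu$. It is a separated Deligne--Mumford stack, smooth of dimension $d=\langle2\rho,\nu\rangle$. Any quasi-compact open part of it becomes a scheme when $K^v$ is small enough (\cite{Var04}, \cite{AH}). It is empty unless $\nu$ is in the coroot lattice, and in that case $d$ is even. By definition,
$$E(J_\nu)=H_c^{\bullet+d}(\Ig^\nu_{\overline k},\Ql)(d/2).$$

If $\epsilon$ and $\nu-\epsilon$ are dominant, a modification of type $t^\nu$ factors uniquely into modifications of types $t^\epsilon$ and $t^{\nu-\epsilon}$, in either order. So the partial Frobenius defines a finite universal homeomorphism $D_\epsilon$ of $\Ig^\nu$. This applies to all fundamental coweights. The resulting maps commute, and we obtain $D_\lambda$ for every dominant $\lambda$. The map $D_\nu$ is the $q_v$-Frobenius. On $E(J_\nu)$ we have
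\begin{equation}\label{eq:eta}
\vartheta_\lambda=\pm q_v^{-\langle\rho,\lambda\rangle}D_\lambda^*,
\end{equation}
with a sign depending only on $\lambda$.

Put $\mathcal J:=T(F_v)\times G(\A^v)$. This is the $\varphi$-centralizer of $t^\nu$ in $G(\breve\A)$.

\begin{lemma}\label{lem:points}
We have
$$\Ig^\nu(\overline k)=G(\breve F)\big\backslash\{(b,g)\in G(\breve F)\times G(\breve\A)\mid g^{-1}b\varphi(g)=t^\nu\}\big/T(\mathcal O_v)K^v.$$
The Hecke correspondences away from $v$ act by right translation on $g$, and $D_\lambda$ acts by right translation by $\lambda(\varpi)\in T(F_v)$.
\end{lemma}

\begin{proof}
Every $G$-torsor over $\breve F$ is trivial. So a point is given by a pair $(b,g)$ with $g^{-1}b\varphi(g)\in\breve Kt^\nu\breve K$, modulo $G(\breve F)\times\breve K$. This double coset is a single $\varphi$-conjugacy class under $\breve K$, by Lang's theorem away from $v$ and by \cite[Theorem 2.1.2]{GHKR} at $v$. The stabilizer of $t^\nu$ is $\breve K\cap\mathcal J=T(\mathcal O_v)K^v$. Finally, the $\deg v$ partial Frobenii that make up $D_\epsilon$ multiply $g$ by $t^\epsilon\varphi(t^\epsilon)\cdots\varphi^{\deg v-1}(t^\epsilon)=\epsilon(\varpi)$.
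\end{proof}

\begin{lemma}\label{lem:ft}
For generic $\nu$, the stack $\Ig^\nu$ is of finite type.
\end{lemma}

\begin{proof}
Identify $G$ with $G^*$ over $\breve F$. Then $\varphi=\operatorname{Ad}(b_1)\circ\varphi^*$, where $\varphi^*$ is the Frobenius of $G^*$ and $b_1\in G^*(\breve F)$ satisfies $(b_1\varphi^*)^m=(\varphi^{*})^m$ for some $m\geq1$. Let $(b,g)$ be as in Lemma \ref{lem:points}. Then $g$ defines a $G^*$-bundle $\mathcal E$ on $X_{\overline k}$, and $bb_1$ defines a rational isomorphism from the Frobenius twist of $\mathcal E$ to $\mathcal E$. Its poles are bounded independently of $(b,g)$. Its Newton point is $\nu$ at $v$ and zero elsewhere. It suffices to show that the bundles $\mathcal E$ form a bounded family.

By \cite{Har}, there is a constant $C$ such that every $\mathcal E$ has a $B$-reduction whose line bundles satisfy $\deg\mathcal L_\alpha\geq-C$ for all simple roots $\alpha$. We need an upper bound for these degrees.

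Fix $\alpha$. Let $P$ be the corresponding maximal parabolic and $\omega\in X^*(T)$ a positive multiple of the corresponding fundamental weight. The Weyl module of highest weight $\omega$ gives a vector bundle containing $\mathcal L_\omega$. All other weights of this module are $\leq\omega-\alpha$. So the quotient by $\mathcal L_\omega$ is filtered by line bundles of degree at most $\deg\mathcal L_\omega-\deg\mathcal L_\alpha+C'$, with $C'$ constant. If $\deg\mathcal L_\alpha$ is large, every rational map with bounded poles from the Frobenius twist of $\mathcal L_\omega$ to this quotient vanishes. Then $bb_1$ is $\varphi^*$-conjugate to some $b'\in P(\breve F)$.

The orders of $\omega(b')\in\breve F^\times$ at the points above a place $x$ add up to $0$ if $x\neq v$. For $x=v$ they add up to $\langle w\omega,\nu\rangle\ne0$, for some $w\in W$. This is impossible, because a principal divisor has degree zero.
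\end{proof}

\subsection{Contracting operators}

\begin{proposition}\label{prop:cone}
Let $\nu$ be generic and fix $K^v$. There is an open cone $C_\nu\subseteq X_*\otimes\mathbb R$ containing $\nu$ with the following property. Let $f^v$ be a $K^v$-biinvariant test function. Then for all $\lambda\in C_\nu\cap X_*$ of sufficiently large norm, the trace of $D_\lambda^*f^v$ on $H_c^\bullet(\Ig^\nu_{\overline k})$ is the number of its fixed points, weighted by $f^v$.
\end{proposition}

\begin{proof}
After shrinking $K^v$, we may assume that $Y:=\Ig^\nu$ is a scheme. Choose a compactification $\overline Y$ over $k_v$ whose boundary is a Cartier divisor $\partial$. Let $L\supseteq\overline k$ be an algebraically closed field with a real valuation. For $y\in Y(L)$, let $h(y)\geq0$ be the valuation at $y$ of an equation of $\partial$ near the specialization of $y$.

Let $c_1,c_2:Y'\to Y$ be finite maps with $Y'$ normal. There is a normal compactification $\overline Y'$ to which both extend, and the divisors $\overline c_1^*\partial$ and $\overline c_2^*\partial$ both have support $\overline Y'\setminus Y'$. Hence each of $h\circ c_1$ and $h\circ c_2$ is at most a constant multiple of the other, uniformly in $L$.

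The maps $D_\epsilon$ are bijective on $Y(L)$, so all of $X_*$ acts on this set. Apply the previous paragraph to $(D_\epsilon,\mathrm{id})$ for the fundamental coweights. We obtain $r\geq1$ such that $h(D_\epsilon y)\geq r^{-\|\epsilon\|}h(y)$ for all $\epsilon\in X_*$. Since $D_\nu$ is Frobenius, $h(D_\nu y)=q_vh(y)$. Therefore
$$h(D_{m\nu+\epsilon}\,y)\geq q_v^m\,r^{-\|\epsilon\|}\,h(y).$$
If $C_\nu$ is narrow enough, every $\lambda\in C_\nu\cap X_*$ can be written as $m\nu+\epsilon$ in such a way that $q_v^mr^{-\|\epsilon\|}\to\infty$ as $\|\lambda\|\to\infty$. We may also arrange that $\lambda-\nu$ is dominant for large $\lambda\in C_\nu$.

By linearity, assume that $f^v$ is given by one finite \'etale correspondence $(c_1,c_2)$. Put $c_1':=D_\lambda\circ c_1$. For large $\lambda\in C_\nu$ we have $h\circ c_1'\geq2\,h\circ c_2$. Applying this to the divisorial valuations of a normal compactification $\overline Y'$ adapted to $(c_1',c_2)$, we get
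$$(\overline c_1')^*\partial\geq2\,\overline c_2^*\partial.$$
So the compactified correspondence is contracting near $\partial$ in the sense of \cite{Var07}.

Apply the Lefschetz--Verdier formula on $\overline Y$ to the extension by zero of $\Ql$. By \cite[Theorem 2.1.3]{Var07}, the local terms along a closed subscheme near which a correspondence is contracting depend only on the restriction of the sheaf to that subscheme. Hence $\partial$ contributes zero. Over $Y$, the map $c_2$ is \'etale, and $c_1'$ has zero differential because it factors through Frobenius. So each fixed point is transversal and contributes $1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

In this section $c$ is regular and elliptic.

\subsection{Global packets}\label{ss:packet}

Let $\sigma\in c$, and let $\mathfrak m\subseteq\mathcal B$ be the corresponding maximal ideal. Let $H_V[\sigma]\subseteq H_V$ be the subspace of vectors killed by a power of $\mathfrak m$. The following lemma takes the place of the Hecke eigensheaf property in \cite{Fu}.

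\begin{lemma}\label{lem:eigen}
To each representation $\psi$ of $S_\sigma$ one can attach a graded representation $H_\psi[\sigma]$ of $G(\A)$, defined up to isomorphism and additive in $\psi$, such that:
\begin{enumerate}
\item if $\psi=V|_{S_\sigma}$, then $H_\psi[\sigma]\cong H_V[\sigma]$;
\item if $\psi$ is the generalized $z$-eigenspace of $\sigma(w)$ on $V$, where $w\in\mathcal W_F$, then $H_\psi[\sigma]$ is isomorphic to the generalized $z$-eigenspace of $w$ on $H_V[\sigma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit of $\sigma$ is closed and $\Gh$ is reductive. So evaluation at $\sigma$ gives surjections $\Hom_\cV(V,V')\to\Hom_{S_\sigma}(V,V')$. If an endomorphism $u$ of $V$ vanishes at $\sigma$, then $u^{\dim V}\in\mathfrak m\End_\cV(V)$ by the Cayley--Hamilton theorem.

Let $\widehat\cV$ be obtained from $\cV$ by completing the morphisms $\mathfrak m$-adically and then adjoining direct summands. By the above, idempotents and isomorphisms lift along evaluation at $\sigma$. Every representation of $S_\sigma$ is a summand of some $V|_{S_\sigma}$. Hence the isomorphism classes of objects of $\widehat\cV$ correspond bijectively to those of representations of $S_\sigma$.

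The functor $V\mapsto H_V[\sigma]$ extends to $\widehat\cV$. This defines $H_\psi[\sigma]$ and gives Part 1. For Part 2, factor the characteristic polynomial of the tautological automorphism $w$ over the completion of $\mathcal B$ by Hensel's lemma. The resulting projector lifts the projector onto $\psi$.
\end{proof}

This completes the definition \eqref{eq:theta}. We have $H_\psi[\sigma]=0$ if $Z$ acts on $\psi$ by a non-trivial character. By Parts 2--4 of Theorem \ref{thm:laf} and Chebotarev's theorem,
\begin{equation}\label{eq:cusp}
\bigoplus_{\sigma\in c}H_{\mathbf 1}[\sigma]=\cA_c(G).
\end{equation}

\subsection{The cohomology of $\Ig^\nu$ as a weight space}

\begin{lemma}\label{lem:v}
There are infinitely many places $v$ at which the Frobenius class of $c$ has a representative $\chi\in\Th$ such that:
\begin{enumerate}
\item $\chi(\beta)\neq1$ for every non-empty sum $\beta$ of positive roots of $\Gh$;
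\item the centralizer of $\chi$ in $\Gh$ is $\Th$;
\item $\chi(\alpha)\neq q_v$ for every root $\alpha$ of $\Gh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma\in c$, and let $\mathsf M$ be the Zariski closure of its image. It is reductive with finite center, so its abelian quotients are finite. Hence the closure of the image of the geometric Galois group contains $\mathsf M^\circ$.

The eigenvalues of $\operatorname{Ad}\sigma(g)$, for $g\in\Gamma$, have bounded degree over $\mathbb Q_\ell$. So the roots of unity among them are all killed by one integer $m$. By regularity, there is $g$ in the geometric Galois group such that $\sigma(g)^m$ is regular semisimple. No root value of $\sigma(g)$ equals the value at $g$ of the cyclotomic character, since that value is $1$. Both conditions on $g$ are open in $\Gamma$. By Chebotarev's theorem there are infinitely many $v$ for which Part 3 holds and no $\chi(\alpha)$ is a root of unity.

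Choose a homomorphism $y:\Ql^\times\to\mathbb Q$ which is non-zero on all $\chi(\alpha)$. Replace $\chi$ by the Weyl conjugate for which $y\circ\chi$ is strictly dominant. Then Parts 1 and 2 hold.
\end{proof}

Fix a finite set $S$ outside which $c$ is unramified and $G$ is split. Fix $v\notin S$ and $\chi$ as in Lemma \ref{lem:v}. Let $K^v$ be a level away from $v$ that is hyperspecial outside $S$, and let $K_v\supseteq I$ be hyperspecial. Let $\mathbb T$ be the spherical Hecke algebra outside $S\cup\{v\}$, and view $c$ as a character of $\mathbb T$. Conjugate each $\sigma\in c$ so that $\sigma(\Fr_v)=\chi$. Then $S_\sigma\subseteq\Th$.

\begin{lemma}\label{lem:exponent}
The group $S_\sigma$ is killed by $|W|$.
\end{lemma}

\begin{proof}
Let $s\in S_\sigma$. Its centralizer is connected, since $\Gh$ is simply connected. This centralizer contains the image of $\sigma$, so its center is finite. Thus its Weyl group $W'\subseteq W$ has finite fixed group in $\Th$. The norm map of $W'$ on $\Th$ is then trivial, and it sends $s$ to $s^{|W'|}$.
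\end{proof}

\begin{proposition}\label{prop:weight}
Let $\nu$ be generic, and let $E(J_\nu)_{\chi,c}$ be the generalized eigenspace for the character $(\chi,c)$ of $\Ql[X_*]\otimes\mathbb T$. Then $\bigoplus_{\sigma\in c}H_{\nu|S_\sigma}[\sigma]^{K^vK_v}$ is finite-dimensional. For every test function $f_S$ of the given level,
$$\tr(f_S\mid E(J_\nu)_{\chi,c})=\sum_{\sigma\in c}\tr\big(f_S\otimes e^S\mid H_{\nu|S_\sigma}[\sigma]\big).$$
\end{proposition}

\begin{proof}
Both sides vanish unless $\nu$ is in the coroot lattice, so assume that it is. Put $V:=V_\nu$. Let $\mathfrak n$ be the maximal ideal of $\Ql[X_*][\Fr]$ given by $\vartheta_\epsilon\mapsto\chi(\epsilon)$ and $\Fr\mapsto\chi(\nu)$.

Let $\lambda\neq\nu$ be a weight of $V$. By \eqref{eq:ES}, the operator $\Fr-\vartheta_\lambda$ is nilpotent on $E(V[\lambda]\otimes J_\lambda)$. It does not lie in $\mathfrak n$, because $\chi(\lambda)\neq\chi(\nu)$ by Lemma \ref{lem:v}. So this module vanishes after localization at $\mathfrak n$. Theorems \ref{thm:ab} and \ref{thm:nearby} and Lemma \ref{lem:ST} now give
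$$(H_V^{K^vI})_{\mathfrak n}\cong E(Z_V)_{\mathfrak n}\cong E(J_\nu)_{\mathfrak n},$$
where $X_*$ acts on the left by the Hecke operators $\theta_\epsilon$. By Lemma \ref{lem:ft} and \eqref{eq:ES}, the right side is the finite-dimensional generalized $\chi$-eigenspace of $E(J_\nu)$. So the left side is the $\mathfrak n$-power torsion submodule of $H_V^{K^vI}$.

This submodule is finite-dimensional and stable under $\mathcal B$. By Theorem \ref{thm:laf} and Chebotarev's theorem, its $c$-part is the direct sum of its intersections with the $H_V[\sigma]$, for $\sigma\in c$. The $\chi(\nu)$-eigenspace of $\sigma(\Fr_v)$ on $V$ is the line $V[\nu]$. So Lemma \ref{lem:eigen} gives
$$E(J_\nu)_{\chi,c}\cong M_\chi,\qquad M:=\bigoplus_{\sigma\in c}H_{\nu|S_\sigma}[\sigma]^{K^vI},$$
where $M_\chi$ is the generalized $\chi$-eigenspace for the $\theta_\epsilon$.

It remains to compare $M_\chi$ with the space $M^{K_v}$ of spherical vectors. Let $M'\subseteq M$ be the generalized eigenspace for the center of the Iwahori--Hecke algebra at the orbit $W\chi$. It is a union of finite-dimensional submodules. It contains $M_\chi$, and it contains $M^{K_v}$ by Part 2 of Theorem \ref{thm:laf}.

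By Parts 2 and 3 of Lemma \ref{lem:v}, the unramified principal series with parameter $\chi$ is irreducible. So its Iwahori invariants are the only simple subquotient of $M'$. In this simple module, the $\chi$-eigenspace and the spherical subspace are both lines. Hence the length of $M'$ equals both $\dim M_\chi$ and $\dim M^{K_v}$, and it is finite. The same holds in each degree and in each generalized eigenspace of $f_S$, so the traces agree.
\end{proof}

\subsection{The trace on $\Ig^\nu$ as a sum of orbital integrals}

Let $\phi_\lambda$ be the invariant probability measure on $\lambda(\varpi)T(\mathcal O_v)$. If $\lambda$ is strictly dominant, its support consists of strongly regular elements.

Let $a\in(T/W)(F)$ be strongly regular. The field $\breve F$ has dimension at most one. So $H^1$ of connected reductive groups and $H^2$ of tori vanish over it. It follows that the elements of $G(\breve F)$ above $a$ form one non-empty conjugacy class. Choose $\gamma_0$ in this class, and choose $b_0\in G(\breve F)$ with $b_0\varphi(\gamma_0)b_0^{-1}=\gamma_0$. The centralizer of $\gamma_0$, with Frobenius $\operatorname{Ad}(b_0)\circ\varphi$, is $T_a$.

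\begin{definition}
Let $\delta\in\mathcal J$ lie above $a$. Choose $y\in G(\breve\A)$ with $y\delta y^{-1}=\gamma_0$. Then $y\varphi(y)^{-1}b_0^{-1}\in T_a(\breve\A)$, and we let $\inv(\delta)$ be its image in $X_*(T_a)_\Gamma$. The element $\delta_v\in T(F_v)$ identifies $X_*$ with $X_*(T_a)$. We write $\nu\mapsto\overline\nu_\delta$ for the resulting surjection $X_*\to X_*(T_a)_\Gamma$.
\end{definition}

From now on we shrink the cone $C_\nu$ so that its closure meets the root hyperplanes, and the hyperplanes $\langle w\omega,-\rangle=0$, only at the origin.

\begin{proposition}\label{prop:sum}
Let $\nu$ be generic and let $f^v$ be $K^v$-biinvariant. For $\lambda\in C_\nu\cap X_*$ of sufficiently large norm,
$$\tr\big(D_\lambda^*f^v\mid H_c^\bullet(\Ig^\nu_{\overline k})\big)=\sum_a m(a)\sum_{\delta:\ \inv(\delta)+\overline\nu_\delta=0}O_\delta(\phi_\lambda\otimes f^v).$$
Here $a$ runs over the strongly regular points of $(T/W)(F)$ with $T_a$ anisotropic, $\delta$ runs over the conjugacy classes of $\mathcal J$ above $a$, and
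$$m(a):=|\ker^1(F,T_a)|\cdot\vol(T_a(F)\backslash T_a(\A)).$$
\end{proposition}

\begin{proof}
By Proposition \ref{prop:cone} we have to count fixed points. By Lemma \ref{lem:points}, $\Ig^\nu(\overline k)$ is a disjoint union of double coset spaces
$$I_b\backslash\mathcal J/T(\mathcal O_v)K^v.$$
Here $b$ runs over the $\varphi$-conjugacy classes of $G(\breve F)$ that are adelically $\varphi$-conjugate to $t^\nu$, and $I_b\subseteq G(\breve F)$ is the $\varphi$-centralizer of $b$.

As in the trace formula for a discrete subgroup, the weighted number of fixed points is a sum over the $G(\breve F)$-classes of pairs $(b,\gamma)$ with $\gamma\in I_b$. If such a pair contributes, then $\gamma$ is strongly regular, and its image $a$ in $T/W$ is fixed by $\varphi$. The stabilizer of the pair is $T_a(F)$. The image $\delta$ of $\gamma$ in $\mathcal J$ has centralizer $T_a(\A)$. So the pair contributes
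$$\vol(T_a(F)\backslash T_a(\A))\,O_\delta(\phi_\lambda\otimes f^v).$$

We claim that $T_a$ is anisotropic. The subspace of $X^*(T)\otimes\mathbb R$ fixed by a subgroup of $W$ is an intersection of root hyperplanes. So if $T_a$ is isotropic, a fixed multiple $\xi$ of some $w\omega$ is an $F$-rational character of $T_a$. The order of $\xi(\gamma)\in F^\times$ at $v$ is $\langle\xi,\lambda\rangle$. Its divisor away from $v$ is bounded in terms of the support of $f^v$. For large $\lambda\in C_\nu$ this contradicts the product formula.

It remains to count the pairs that give a fixed $\delta$. These are the pairs which are $G(\breve\A)$-conjugate to $(t^\nu,\delta)$. The classes of pairs above $a$ are the $(sb_0,\gamma_0)$ with $s\in B(F,T_a)$. Conjugation by $y$ takes $(t^\nu,\delta)$ to
$$\big((yt^\nu y^{-1})\cdot(y\varphi(y)^{-1}b_0^{-1})\cdot b_0,\ \gamma_0\big).$$
The product of the first two factors is a class in $B(\A,T_a)$, with image $\overline\nu_\delta+\inv(\delta)$ in $X_*(T_a)_\Gamma$. By Theorem \ref{thm:kot}, this class has $|\ker^1(F,T_a)|$ preimages $s$ if its image is zero, and none otherwise.
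\end{proof}

\subsection{Equi-distribution of Kottwitz invariants}\label{ss:equi}

Let $G,G'$ be inner forms, and let $f=f_S\otimes e^S$ and $f'=f'_S\otimes e^S$ match. Enlarge $S$ so that $c$ is unramified outside $S$. Choose $v$ and $\chi$ as above, and levels under which $f_S$ and $f'_S$ are biinvariant. For generic $\nu$, let $C_\nu$ be a cone that works for both groups.

\begin{lemma}\label{lem:nested}
There is a set $\Sigma$ of generic representatives for $X_*/|W|X_*$ such that the open cone $C:=\bigcap_{\nu\in\Sigma}C_\nu$ is non-empty.
\end{lemma}

\begin{proof}
Every coset of $|W|X_*$ meets every non-empty open cone. Choose a generic representative $\nu_1$ of the first coset. Given $\nu_1,\dots,\nu_i$, choose a representative $\nu_{i+1}$ of the next coset inside $C_{\nu_1}\cap\dots\cap C_{\nu_i}$. It is generic, and it lies in the intersection of the first $i+1$ cones.
\end{proof}

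\begin{proof}[Proof of Theorem \ref{thm:packet}]
By Lemma \ref{lem:exponent}, the restrictions $\nu|S_\sigma$ for $\nu\in\Sigma$ run over all characters of $S_\sigma$, each equally often. So Proposition \ref{prop:weight} shows that $\bigoplus_{\sigma\in c}\Pi_\sigma^{K^vK_v}$ is finite-dimensional. Since $S$ and the level at $S$ are arbitrary, this proves admissibility.

For $\lambda\in X_*$ and $h\in\mathbb T$, put
$$L_G(\lambda,h):=\frac1{|\Sigma|}\sum_{\nu\in\Sigma}\tr\big(\vartheta_\lambda\,(f_S\otimes h)\mid E(J_\nu)\big).$$
Define $L_{G'}$ in the same way, using $G'$ and $f'_S$. Both are finite linear combinations of characters of $\Ql[X_*]\otimes\mathbb T$. By Proposition \ref{prop:weight}, the coefficient of $(\chi,c)$ in $L_G$ is
\begin{equation}\label{eq:coefficient}
\sum_{\sigma\in c}\frac1{|S_\sigma|}\sum_{\psi\in\Hom(S_\sigma,\Ql^\times)}\tr(f\mid H_\psi[\sigma])=\frac{\Theta_c^G(f)}{|Z|}.
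\end{equation}

If $T_a$ is anisotropic, then $X_*(T_a)_\Gamma$ is a finite group killed by $|W|$. So for each $\delta$, the classes $\overline\nu_\delta$ with $\nu\in\Sigma$ run over this group, each element occurring equally often. Thus the proportion of $\nu\in\Sigma$ with $\inv(\delta)+\overline\nu_\delta=0$ is $|X_*(T_a)_\Gamma|^{-1}$, whatever $\inv(\delta)$ is.

Fix $h$. For all large $\lambda\in C\cap X_*$, Proposition \ref{prop:sum} and \eqref{eq:eta} give
$$L_G(\lambda,h)=\pm q_v^{-\langle\rho,\lambda\rangle}\sum_a\frac{m(a)}{|X_*(T_a)_\Gamma|}\Big(\sum_{\delta_v}O_{\delta_v}(\phi_\lambda)\Big)\,SO_a(f_S)\,SO_a(h),$$
where $\delta_v$ runs over the elements of $T(F_v)$ above $a$. The right side depends on $G$ and $f_S$ only through the numbers $SO_a(f_S)$. Hence $L_G(\lambda,h)=L_{G'}(\lambda,h)$ for all large $\lambda\in C\cap X_*$.

This set of $\lambda$'s contains a translate of every finite subset of $X_*$. A finite linear combination of characters of $X_*$ that vanishes on such a set vanishes identically. So $L_G(\lambda,h)=L_{G'}(\lambda,h)$ for all $\lambda$ and all $h$. Comparing the coefficients \eqref{eq:coefficient} of $(\chi,c)$ finishes the proof.
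\end{proof}

If $c$ is stable, then $\Pi_\sigma=H_{\mathbf 1}[\sigma]$ for all $\sigma\in c$. By \eqref{eq:cusp}, $\Theta^G_c$ is then the character of $\cA_c(G)$. This proves Part 1 of Theorem \ref{thm:main}. Stability is the case $f^*=0$.

\subsection{Transfer to the split form}\label{ss:transfer}

For Part 2 of Theorem \ref{thm:main}, we need a test function that has non-zero trace on $\cA_c(G)$ and admits a transfer. We construct one from the local formula that underlies \cite{Fu}.

Let $M$ be a Levi subgroup of $G$ over a completion $F_x$, and let $M^*$ be the corresponding Levi subgroup of $G^*$. The center of $M^*$ is connected, so $M\cong M^*_b$ for a basic $b\in B(M^*)$. Choose $\mu$ with $b\in B(M^*,\mu)$, and let $V^M_\mu$ be the corresponding representation of $\widehat M$.

For an irreducible representation $\tau$ of $M(F_x)$, \cite[Theorem 6.5.2]{HKW} gives a virtual representation $\tau^*$ of $M^*(F_x)$ of finite length such that, for strongly regular elliptic $g^*$,
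\begin{equation}\label{eq:hkw}
\Theta_{\tau^*}(g^*)=\pm\sum_{g}\ \sum_{\overline\lambda=\inv[b](g^*,g)}\dim V^M_\mu[\lambda]\;\Theta_\tau(g).
\end{equation}
Here $g$ runs over the conjugacy classes in $M(F_x)$ stably conjugate to $g^*$, and the sign depends only on $\mu$. The paper \cite{HKW} is written for $p$-adic fields. We use the formula for all non-archimedean local fields, as it is stated and used in \cite[Section 2.6]{Fu}. It enters only in this subsection.

Let $M^1\subseteq M(F_x)$ and $M^{*1}\subseteq M^*(F_x)$ be the common kernels of the unramified characters.

\begin{lemma}\label{lem:local}
Let $\tau$ be an irreducible supercuspidal representation of $M(F_x)$. There are test functions $\phi$ on $M^1$ and $\phi^*$ on $M^{*1}$ with the same stable orbital integrals, such that $\phi$ is an idempotent and $\tr\tau(\phi)>0$.
\end{lemma}

\begin{proof}
Let $\phi$ be the idempotent given by a diagonal matrix coefficient of an irreducible summand of $\tau|_{M^1}$. By \cite{HC}, its orbital integral at a strongly regular $g\in M^1$ is a fixed multiple of $\Theta_\tau(g^{-1})$ if $g$ is elliptic, and is zero otherwise.

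Let $\phi^*$ be the restriction to $M^{*1}$ of the Euler--Poincar\'e function of $\tau^*$. Its orbital integral at an elliptic $g^*\in M^{*1}$ is $\Theta_{\tau^*}((g^{*})^{-1})$, and its trace on every properly induced representation is zero \cite[Section III.4]{SS}. So the constant terms of $\phi^*$ have trace zero on all irreducible representations of proper Levi subgroups. By the density theorem of \cite{Kaz}, its non-elliptic regular orbital integrals vanish.

Given $g$ and a weight $\lambda$ of $V^M_\mu$, there is exactly one conjugacy class $g^*$ with $\inv[b](g^*,g)=\overline\lambda$ (see \cite[Section 4.4]{Fu}). Summing \eqref{eq:hkw} over a stable class therefore gives
$$\sum_{g^*}\Theta_{\tau^*}(g^*)=\pm\dim V^M_\mu\sum_g\Theta_\tau(g).$$
So a multiple of $\phi^*$ has the same stable orbital integrals as $\phi$.
\end{proof}

\begin{proof}[Proof of Part 2 of Theorem \ref{thm:main}]
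One implication follows at once from Part 1. For the other, suppose that $\cA_c(G)\neq0$. Choose $S$ so that $\Pi:=e^S\cA_c(G)$ is non-zero. It is an admissible representation of $G(F_S)$. Choose a parabolic subgroup $P=MU$ over $F_S$ such that the Jacquet module $\Pi_U$ has an irreducible supercuspidal subquotient $\tau$. Let $\phi$ and $\phi^*$ be the products over $x\in S$ of the functions of Lemma \ref{lem:local}.

Let $z$ be an element of the split center of $M(F_S)$ that strictly contracts $U$. We also view $z$ in $M^*(F_S)$. Let $\phi_n$ and $\phi_n^*$ be the translates of $\phi$ and $\phi^*$ by $z^n$. Choose a compact open subgroup $K_1\subseteq G(F_S)$ with an Iwahori factorization, such that $\phi$ is biinvariant under $K_M:=K_1\cap M(F_S)$. Let $f_n$ be the image of $\phi_n$ under the linear map
$$\frac{\mathbf 1_{K_MmK_M}}{\vol K_M}\longmapsto\frac{\mathbf 1_{K_1mK_1}}{\vol K_1}.$$
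Define $f_n^*$ from $\phi_n^*$ in the same way.

For large $n$, every $m$ in the support of $\phi_n$ is strictly contracting. Then each element of $K_1mK_1$ is $K_1$-conjugate to an element of $K_MmK_M$, which is unique up to $K_M$-conjugacy \cite{Cas}. So the orbital integrals of $f_n$ equal those of $\phi_n$ at contracting elements of $M(F_S)$, and vanish on all other conjugacy classes. A contracting element determines $P$ and $M$, so its stable classes in $G$ and in $M$ split into the same conjugacy classes. The same holds on $G^*$. Hence $f_n\otimes e^S$ matches $f_n^*\otimes e^S$.

By Casselman's theorem \cite{Cas}, for large $n$ we have
$$\tr(f_n\mid\Pi)=\delta_P(z)^{-n}\tr(\phi_n\mid\Pi_U)=\delta_P(z)^{-n}\sum_{\tau'}\omega_{\tau'}(z)^n\,\tr\tau'(\phi).$$
Here $\tau'$ runs over the finitely many constituents of $\Pi_U$ with $K_M$-fixed vectors, counted with multiplicity, and $\omega_{\tau'}$ is the central character. Since $\phi$ is an idempotent, all the numbers $\tr\tau'(\phi)$ are non-negative, and $\tr\tau(\phi)>0$. So the sum is non-zero for infinitely many $n$. For such a large $n$, Part 1 gives
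$$\tr(f_n^*\otimes e^S\mid\cA_c(G^*))=\tr(f_n\mid\Pi)\neq0.\qedhere$$
\end{proof}

\end{document}
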